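\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The inverse-gap area law is optimal]{A free-fermion clock for gapped spin chains: the inverse-gap area law is optimal up to logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The area law for quantum spin chains bounds the entanglement entropy of a ground state with spectral gap $\Delta$ by $1/\Delta$, up to logarithmic factors. Whether this dependence on the gap is optimal has been open since the bound was proved in 2013. We show that it is. For every small $\Delta$ we construct a stoquastic nearest-neighbor chain, with a fixed local dimension and bounded interactions, whose gap is at least $\Delta$ and whose ground state has entropy at least a constant times $1/(\Delta\log^2(1/\Delta))$. Approximating this state, even to constant accuracy, requires a bond dimension exponential in the same quantity. The construction drives an expander with two clocks made of free fermions. The analysis uses a weighted Galerkin formulation in a basis that depends on the state of the clocks.
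\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the amount of entanglement that the ground state of a quantum spin chain can hold when its spectral gap $\Delta$ is small. Entanglement limits how well a state can be approximated in low-rank formats, and so it governs the cost of tensor network methods. We determine the worst-case growth of the entanglement entropy as $\Delta\to0$, up to logarithmic factors.

Hastings \cite{Has} proved that the entropy across a cut is bounded independently of the length of the chain, with a bound exponential in $1/\Delta$. Arad, Kitaev, Landau and Vazirani \cite{AKLV} reduced the bound to $\tilde O(\Delta^{-1}\log^3d)$, where $d$ is the local dimension. They raised the possibility that this dependence on the gap is tight to within logarithms. The bond dimensions used by the rigorous algorithm of \cite{ALVV} are correspondingly exponential in $1/\Delta$.

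The known examples fall well short of this bound. Irani \cite{Ira} and Gottesman and Hastings \cite{GH} constructed chains whose entropy grows as a power of $1/\Delta$, with exponent $1/4$ up to logarithms in \cite{GH}. Aharonov et al.\ \cite{AHL} showed that quantum expanders can test a large maximally entangled state through a small interface. Recently, Anshu et al.\ \cite{ABH} constructed expanders of depth one and studied the gap dependence of entanglement in frustration-free chains. A Feynman--Kitaev clock \cite{KSV} that carries a depth-one circuit along $n$ sites has a gap of order $n^{-2}$, so this route leads to the exponent $1/2$. We know of no earlier example with a larger exponent.

In this work we reach the exponent $1$. For an absolute constant $d$, we construct chains with gap at least $\Delta$ and ground state entropy
\[
 S\ \ge\ \frac{\mathrm{const}}{\Delta\,\log^2(1/\Delta)} .
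\]
The precise statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. The chains are stoquastic, so the absence of a sign problem does not improve the area law.

The gain comes from the clock. We replace the single hopping particle of the Feynman--Kitaev construction by a ring of order $n$ beads, whose spacings form a half-filled Fermi sea. The energy scale of this ring is $1/n$, rather than $1/n^2$. Some beads apply gates to a data register as they pass, and one ring thereby enforces invariance under one layer of commuting gates. Two rings enforce invariance under two noncommuting layers. Together with one local check, this pins the data close to a maximally entangled state. The rings interfere when both apply their layers at once. We confine this event to a small square in the two-dimensional torus of clock readings, and a wave function can avoid such a square at a small cost in energy.

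Several ingredients of the clock have earlier sources. Nagaj and Wocjan \cite{NW} let free-fermion program particles act on stationary data, in real time. The separation of the positions of impenetrable particles from their labels goes back to Ogata and Shiba \cite{OS}, and our constrained hopping is of the type solved by Alcaraz and Bariev \cite{AB}. Selecting a length by the energy of a confined walker follows the marker construction of Bausch et al.\ \cite{BCL}.

The plan of the analysis resembles that of the study of dynamical low-rank approximation by Yin, Endeve, Hauck and Schnake \cite{YEHS}. They choose a weighted inner product in which each substep of a low-rank integrator is a Galerkin problem in a state-dependent subspace. Convergence then reduces to bounding the projection error of the equilibrium onto such a subspace. Here we certify an equilibrium of \emph{high} rank. With the Fermi sea as the weight, and with a data basis that depends on the clock, each clock becomes a scalar problem that we solve exactly. A projection error estimate then bounds the Hamiltonian from below, and a Galerkin estimate bounds its lowest eigenvalue from above. No theorem of \cite{YEHS} is needed.

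Section~\ref{sec:background} recalls the area law and collects facts about free fermions and expanders. Section~\ref{sec:form} defines the Hamiltonian and derives its weighted formulation. Section~\ref{sec:gap} bounds the gap and the entanglement. Three technical proofs are deferred to Appendix~\ref{app}.

\section{Background}\label{sec:background}

\subsection{Spin chains and the area law}

A \emph{chain} of local dimension $d$ is an operator $\sum_i h_i$ on a finite tensor power of $\mathbb C^d$, where $h_i$ is Hermitian, acts on sites $i$ and $i+1$, and satisfies $\|h_i\|\le1$. It is \emph{stoquastic} if every $h_i$ has real, nonpositive off-diagonal entries in the product basis. We list eigenvalues with multiplicity as $\lambda_1\le\lambda_2\le\cdots$. The \emph{gap} is $\lambda_2-\lambda_1$, so a positive gap means that the ground state is unique.

Across a cut, a unit vector has \emph{Schmidt weights} $\mu_1\ge\mu_2\ge\cdots$, the eigenvalues of its reduced density matrix, and entropy $S=-\sum_i\mu_i\log_2\mu_i$. By the Eckart--Young theorem, $\mu_1+\dots+\mu_r$ is its largest squared overlap with a unit vector of Schmidt rank at most $r$.

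\begin{definition}
Let $S_d(\Delta)$ be the supremum of the ground state entropy over all cuts of all chains with local dimension $d$ and gap at least $\Delta$.
\end{definition}

\begin{theorem}[\cite{AKLV}]\label{thm:AKLV}
For fixed $d$, $S_d(\Delta)\le\Delta^{-1}(\log(1/\Delta))^{O(1)}$ as $\Delta\to0$.
\end{theorem}

\subsection{The XX ring}

Consider the sequences $s\in\{0,1\}^{\Z_K}$ with exactly $q$ ones. Write $s\to\tilde s$ if $\tilde s$ is obtained by replacing $(s_{t-1},s_t)=(0,1)$ with $(1,0)$ for one $t$, and set $(Df)(s)=\sum_{s\to\tilde s}f(\tilde s)$. By the Jordan--Wigner transformation \cite{LSM}, $D$ has an orthonormal eigenbasis of Slater determinants. These are indexed by the $q$-element subsets $J$ of $\{k\in\mathbb R/2\pi\Z: e^{ikK}=(-1)^{q+1}\}$, and the eigenvalues are $\sum_{k\in J}e^{ik}$.

The \emph{Fermi sea} $J_0=\{2\pi j/K: j=-\frac{q-1}2,\dots,\frac{q-1}2\}$ gives a unit eigenvector $\psi$ that is strictly positive and invariant under rotations of $\Z_K$. It satisfies
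\begin{equation}\label{eq:sea}
 D\psi=D^*\psi=\tfrac12E_{K,q}\,\psi,\qquad E_{K,q}=\frac{2\sin(\pi q/K)}{\sin(\pi/K)} .
\end{equation}
At half filling we write $E=E_{K,K/2}$, so that $2K/\pi\le E\le K$. The following lemma is proved in Appendix~\ref{app:xx}.

\begin{lemma}\label{lem:xx}
Let $K\ge4$ be even and $q=K/2$.
\begin{enumerate}
\item[(i)] For $|\varphi|\le\pi$, the operator $E-e^{i\varphi/K}D-e^{-i\varphi/K}D^*$ has the eigenvector $\psi$, with eigenvalue
\[
 E\bigl(1-\cos(\varphi/K)\bigr)\ge\frac{4\varphi^2}{\pi^3K}.
\]
On $\psi^\perp$ it is at least $1/(4K)$.
\item[(ii)] Let $s$ have distribution $\psi^2$, and let $m>0$. With probability at least $1-2K^3e^{-m}$,
\begin{equation}\label{eq:regular}
 \Bigl|\sum_{t\in T}\bigl(s_t-\tfrac12\bigr)\Bigr|\le m\quad\text{for every cyclic interval }T\subset\Z_K .
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{An expander on the data register}

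The data space $\cD=(\mathbb C^4)^{\otimes2n}$ has sites $y=1,\dots,2n$. The basis vectors of site $y$ are labeled by letters $(\xi_y,\zeta_y)\in\F_2^2$. For $1\le i\le n$, \emph{pair} $i$ consists of the sites $n+1-i$ and $n+i$. Let $\Phi$ be the product over all pairs of the state $\phi=\frac12\sum_{u\in\F_2^2}|u,u\rangle$. Across the middle cut, $\Phi$ has $4^n$ equal Schmidt weights.

We use two families of permutation gates.
\begin{itemize}
\item The gate $g_{1,y}$ maps $(\xi_y,\zeta_y)$ to $(\zeta_y,\xi_y+\zeta_y)$.
\item For $y\notin\{n,2n\}$, the gate $g_{2,y}$ adds $\xi_{y+1}$ to $\zeta_y$ and adds $\xi_y$ to $\zeta_{y+1}$. For $y\in\{n,2n\}$ it is the identity.
\end{itemize}
For fixed $\sigma\in\{1,2\}$ the gates $g_{\sigma,y}$ commute. Their products $U_\sigma=\prod_yg_{\sigma,y}$ satisfy $U_1^3=U_2^2=I$ and $U_\sigma\Phi=\Phi$. Let $\Pi_\sigma$ be the orthogonal projection onto the fixed vectors of $U_\sigma$. Let $Q=I-|\phi\rangle\langle\phi|$ act on pair $1$, whose two sites are adjacent.

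\begin{lemma}\label{lem:exp}
For every $n$, with $\gamma=1/1600$,
\[
 (I-\Pi_1)+(I-\Pi_2)+Q\ \ge\ \gamma\,(I-|\Phi\rangle\langle\Phi|).
\]
\end{lemma}

This is a depth-one expander in the spirit of \cite{ABH}, and we claim no novelty for it. The proof in Appendix~\ref{app:exp} is the ping-pong argument used for relative property (T) over polynomial rings \cite{Sha,Kas}.

\section{Formulation of the Hamiltonian}\label{sec:form}

Let $c\ge64$ be a power of two, to be fixed in Section~\ref{sec:main}. Let $K$ be a power of two, and let $m$ be the power of two with $6\ln K\le m<12\ln K$. Set
\begin{equation}\label{eq:param}
 N=\frac{3K}2,\qquad n=\frac N4,\qquad M=cm,\qquad P=\frac{3M}2,\qquad \kappa=\frac1{2KP^2}.
\end{equation}
We always take $K$ sufficiently large in terms of $c$. In particular, $M$ divides $K$, $4$ divides $n$, and
\begin{equation}\label{eq:large}
 \kappa\le\min\Bigl\{\frac1{m^4},\frac1{4K}\Bigr\},\qquad \frac2{K^2}\le\frac\kappa{\ln c},\qquad \frac2{K^3}\le\frac1c .
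\end{equation}
The letter $C$ denotes absolute constants, independent of both $c$ and $K$.

\subsection{The chain}\label{sec:chain}

A \emph{clock} is a ring of sites $y\in\Z_N$. Each site is empty or holds a \emph{bead}. A bead has a label $(j,\pm)$, consisting of a color $j\in\Z_c$ and a sign. Two consecutive beads are \emph{linked} if their distance is $1$ or $2$. There are two clocks, $\sigma=1,2$, and clock $\sigma$ uses the gates $g_{\sigma,y}$. We omit $\sigma$ when only one clock is involved.

The first part of the Hamiltonian moves the beads. For $1\le y\le2n$, put
\begin{equation}\label{eq:ty}
 t(y)=m\Bigl\lfloor\frac{2y}{3m}\Bigr\rfloor,\qquad j(y)=\frac{t(y)}m\bmod c,\qquad\text{so that}\quad 0\le y-\tfrac32t(y)<\tfrac32m .
\end{equation}
For $y\in\Z_N$, the operator $b_y$ annihilates a configuration unless sites $y-1$, $y$ and $y+2$ hold beads and site $y+1$ is empty. In that case it moves the bead at $y$, with its label, to $y+1$. It also applies $g_y$ to the data if $1\le y\le2n$, the moving bead has color $j(y)$, and the bead at $y-1$ has a different color. Define
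\begin{equation}\label{eq:A}
 A=-\sum_{y\in\Z_N}(b_y+b_y^*)+\frac EK\,\#\{\text{beads}\}+\#\{y:\ y\text{ and }y+1\text{ are empty}\}.
\end{equation}

The second part makes the colors come in runs of length $m$. Let $e(\ell)=2-2\cos(\pi/\ell)$, $\alpha=-e'(m)$ and $\beta=e(m)+\alpha m$. The operator $\Lambda$ is the sum of the following terms:
\begin{itemize}
\item $\alpha$ for every bead;
\item $2-\beta$ for every linked pair with labels $(j,-)(j,+)$;
\item $1$ for every \emph{forbidden} linked pair, meaning one whose labels are not of the form $(j,-)(j,-)$, $(j,-)(j,+)$, $(j,+)(j,+)$ or $(j,+)(j+1,-)$;
\item $-|{-}{-}{+}\rangle\langle{-}{+}{+}|-|{-}{+}{+}\rangle\langle{-}{-}{+}|$, acting on the signs of every three successively linked beads of equal color.
\end{itemize}

\begin{definition}
On the tensor product of the two clocks and the data, let
\begin{equation}\label{eq:H}
 H=A_1+\Lambda_1+A_2+\Lambda_2+\kappa Q .
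\end{equation}
\end{definition}

To view $H$ as a chain, fold the rings. For $1\le y\le2n$, position $y$ holds data site $y$ and the sites $y$ and $N+1-y$ of both clocks. Every term of $H$ acts within five consecutive positions and has nonpositive off-diagonal entries. The terms have bounded norm, and boundedly many of them touch any one position. Group the positions in blocks of four and divide $H$ by a constant. The result is a stoquastic chain of local dimension
\begin{equation}\label{eq:d}
 d=\bigl(4(2c+1)^4\bigr)^4 .
\end{equation}
Its middle cut lies between positions $n$ and $n+1$.

\subsection{The valid subspace}

A \emph{valid configuration} of a clock specifies positions and colors, but not signs. It has $K$ beads and no two adjacent empty sites. Its colors form runs of exactly $m$ beads, and the color increases by one from each run to the next. The next lemma, proved in Appendix~\ref{app:valid}, reduces a clock to these configurations.

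\begin{lemma}\label{lem:valid}
We have $A\ge0$ and $\Lambda\ge0$. The Hilbert space of a clock has a subspace $\cV\subset\ker\Lambda$ with the following properties.
\begin{enumerate}
\item[(i)] $\cV$ has an orthonormal basis indexed by the valid configurations. The space $\cV\otimes\cD$ is invariant under $b_y$ and $b_y^*$, which act on this basis as they act on the configurations.
\item[(ii)] $A+\Lambda\ge\kappa$ on $\cV^\perp\otimes\cD$.
\end{enumerate}
\end{lemma}

\subsection{Weighted formulation in a moving basis}

We unroll the ring. Let $\cX$ be the set of integer sequences $x=(x_t)_{t\in\Z}$ with
\[
 s_t:=x_{t+1}-x_t-1\in\{0,1\},\qquad x_{t+K}=x_t+N .
\]
Such a sequence is determined by $x_0$ and by $s\in\{0,1\}^{\Z_K}$, which has $K/2$ ones. We write $\psi(x)=\psi(s)$. Placing a bead of color $\lfloor t/m\rfloor\bmod c$ at each site $x_t\bmod N$ gives a valid configuration. Every valid configuration arises in this way, and it determines $x$ up to powers of the relabeling $(\tau x)_t=x_{t+M}$.

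Since $\tau^{K/M}x=x+N$, each valid configuration occurs $K/M$ times in $\cX_N=\{x\in\cX:0\le x_0<N\}$. We may therefore identify $\cV\otimes\cD$ with the $\tau$-invariant functions $\Psi:\cX\to\cD$, normed by
\[
 \|\Psi\|^2=\frac1N\sum_{x\in\cX_N}\|\Psi(x)\|^2 .
\]
Let $\Prob$ be the probability measure $\psi(x)^2/N$ on $\cX_N$. Under $\Prob$, the value $x_0$ is uniform and independent of $s$.

A forward hop $x\to\tilde x$ increases $x_t$ by one for all $t$ in one residue class modulo $K$. These hops correspond exactly to the moves $s\to\tilde s$. We write $\tilde x\sim x$ for a hop in either direction. The \emph{reading} of the clock is its mean displacement
\[
 X(x)=\frac1K\sum_{t=0}^{K-1}\bigl(x_t-\tfrac32t\bigr).
\]
It increases by $1/K$ under a forward hop, by $1$ under $x\mapsto x+1$, and by $P$ under $\tau$. Given $s$, the reading modulo $P$ is uniform on a translate of $\Z_P$. Hence
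\begin{equation}\label{eq:unif}
 \Prob\bigl(\dist(X,P\Z)\le R\bigr)\le\frac{2R+1}P,\qquad \Prob\bigl(\dist(X,P\Z)<3m\bigr)\le\frac{6m}P=\frac4c .
\end{equation}

The moving basis records the gates that have been applied. For $1\le y\le2n$, let $\nu_y(x)$ be the unique integer $\nu$ with $x_{t(y)-\nu M}\le y<x_{t(y)-\nu M+M}$, and set
\[
 G(x)=\prod_{y=1}^{2n}g_y^{\nu_y(x)} .
\]
The beads that trigger $g_y$ are those whose index is congruent to $t(y)$ modulo $M$. Thus a forward hop increases $\nu_y$ by one if it applies $g_y$, and otherwise leaves $\nu_y$ unchanged. Also $\nu_y(\tau x)=\nu_y(x)+1$. Because the gates of one clock commute, on $\cV\otimes\cD$ we obtain
\begin{equation}\label{eq:gauge}
 (A\Psi)(x)=E\,\Psi(x)-\sum_{\tilde x\sim x}G(x)G(\tilde x)^{-1}\Psi(\tilde x),\qquad G(\tau x)=UG(x)=G(x)U .
\end{equation}
By \eqref{eq:sea}, $\sum_{\tilde x\sim x}\psi(\tilde x)=E\psi(x)$. Expanding the square below therefore gives the weighted form of $A$: for $\Psi=\psi f$,
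\begin{equation}\label{eq:weighted}
 \langle\Psi,A\Psi\rangle=\frac1N\sum_{x\in\cX_N}\ \sum_{x\to\tilde x}\psi(x)\psi(\tilde x)\,
 \bigl\|G(\tilde x)^{-1}f(\tilde x)-G(x)^{-1}f(x)\bigr\|^2 .
\end{equation}

\begin{definition}
A sequence $x\in\cX$ is \emph{regular} if \eqref{eq:regular} holds. It is \emph{idle} if it is regular and $\dist(X(x),P\Z)\ge3m$. Both properties are $\tau$-invariant.
\end{definition}

An idle clock has no partly applied layer, and a clock is idle most of the time.

\begin{lemma}\label{lem:idle}
If $x$ is idle and $(l-1)P<X(x)<lP$ with $l\in\Z$, then $G(x)=U^l$. Moreover,
\[
 \Prob(x\text{ is not regular})\le2K^{-3},\qquad \Prob(x\text{ is not idle})\le5/c .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:gauge} we may assume $l=0$, so that $-P+3m\le X\le-3m$. The displacements $x_t-\frac32t$ have increments $s_t-\frac12$. By regularity they differ from each other, and hence from $X$, by at most $m$. Then \eqref{eq:ty} gives
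\[
 x_{t(y)}\le\tfrac32t(y)+X+m<y,\qquad x_{t(y)+M}\ge\tfrac32t(y)+P+X-m\ge\tfrac32t(y)+2m>y .
\]
Hence $\nu_y(x)=0$ for all $y$. The probability bounds follow from Lemma~\ref{lem:xx}(ii), $m\ge6\ln K$, \eqref{eq:unif} and \eqref{eq:large}.
\end{proof}

\section{Spectral gap and entanglement}\label{sec:gap}

We first solve the problem for one clock. We then compare the ground state of $H$ with the unit vector
\[
 \Theta=\psi\otimes\psi\otimes\Phi\in\cV\otimes\cV\otimes\cD .
\]

\subsection{Coercivity of one clock}

Let $\cP$ be the orthogonal projection in $\cV\otimes\cD$ onto $\{\psi Gv: v\in\cD,\ Uv=v\}$. These functions are $\tau$-invariant by \eqref{eq:gauge}.

\begin{lemma}\label{lem:one}
On $\cV\otimes\cD$ we have $A\ge\kappa(I-\cP)$.
\end{lemma}

\begin{proof}
Write $\Psi=GF$. By \eqref{eq:gauge}, $F(\tau x)=U^{-1}F(x)$, and $A$ acts on $F$ as the scalar operator $F\mapsto EF(x)-\sum_{\tilde x\sim x}F(\tilde x)$. In an eigenbasis of $U$, it suffices to treat scalar functions with
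\[
 F(\tau x)=e^{i\vartheta}F(x),\qquad\vartheta\in\{0,\pi,\pm2\pi/3\}.
\]
The translation $x\mapsto x+1$ acts unitarily on this finite-dimensional space and commutes with $A$. On each of its eigenspaces, $F(x)=e^{i\varphi X(x)}f(s)$ for some $\varphi\in(-\pi,\pi]$, and $A$ acts on $f$ as the operator in Lemma~\ref{lem:xx}(i).

The component of $f$ orthogonal to $\psi$ has energy at least $1/(4K)\ge\kappa$ per unit mass. Since $\psi$ is rotation invariant and $X(\tau x)=X(x)+P$, the component along $\psi$ vanishes unless $\varphi P\equiv\vartheta\pmod{2\pi}$. In that case there are two possibilities. If $\varphi=\vartheta=0$, the component lies in the range of $\cP$ and has energy zero. Otherwise $|\varphi|\ge2\pi/(3P)$, and its eigenvalue is at least $16/(9\pi KP^2)\ge\kappa$.
\end{proof}

\subsection{Projection error and a lower bound}

The range of $\cP$ is described in the moving basis. Replacing it by a fixed basis causes an error that is small uniformly in $n$.

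\begin{lemma}\label{lem:lower}
On the full Hilbert space,
\begin{equation}\label{eq:lower}
 H\ \ge\ \kappa\Bigl(\gamma\bigl(I-|\Theta\rangle\langle\Theta|\bigr)-\frac{18}{\sqrt c}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:valid}, $\cV\otimes\cV\otimes\cD$ is invariant under $H$, and $H\ge\kappa$ on its orthogonal complement. It remains to prove \eqref{eq:lower} on $\cV\otimes\cV\otimes\cD$.

For one clock, consider the isometries $W:v\mapsto\psi Gv$ and $W_0:v\mapsto\psi v$ on the range of $\Pi$. By Lemma~\ref{lem:idle}, $G(x)v=v$ for idle $x$, so $\|W-W_0\|\le2\sqrt{5/c}$. Since $\cP=WW^*$ and $\cP^0:=|\psi\rangle\langle\psi|\otimes\Pi=W_0W_0^*$, the projection error satisfies
\[
 \|\cP-\cP^0\|\le4\sqrt{5/c}\le9/\sqrt c .
\]
Applying Lemma~\ref{lem:one} to each clock gives
\[
 H\ge\kappa\bigl(B-18/\sqrt c\bigr),\qquad B=(I-\cP_1^0)+(I-\cP_2^0)+Q .
\]
The operator $B$ commutes with the projection onto $\psi$ in either clock. If either clock is orthogonal to $\psi$, then $B\ge1$. On $\psi\otimes\psi\otimes\cD$, it is the operator of Lemma~\ref{lem:exp}. Thus $B\ge\gamma(I-|\Theta\rangle\langle\Theta|)$.
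\end{proof}

\subsection{A Galerkin bound for the ground energy}

The vector $\Theta$ is not a good trial state, because it does not follow the gates while they are being applied. We instead use a Galerkin space whose data vector moves with the clocks.

Let $x$ and $x'$ describe clocks $1$ and $2$. Call $(x,x')$ \emph{admissible} if both are regular and at least one is idle. On admissible pairs define the unit vector
\[
 v(x,x')=\begin{cases}G_1(x)\Phi&\text{if $x'$ is idle},\\ G_2(x')\Phi&\text{if $x$ is idle}.\end{cases}
\]
By Lemma~\ref{lem:idle}, both expressions equal $\Phi$ when both clocks are idle. By \eqref{eq:gauge}, $v$ is $\tau$-invariant in each variable. The Galerkin space consists of the functions
\[
 \Psi_w(x,x')=\psi(x)\psi(x')\,w(x,x')\,v(x,x'),
\]
where the scalar function $w$ is $\tau$-invariant in each variable and vanishes on inadmissible pairs. The gates disappear from the energy on this space.

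\begin{lemma}\label{lem:gal}
For every such $w$,
\begin{equation}\label{eq:gal}
 \langle\Psi_w,A_1\Psi_w\rangle=\frac1{N^2}\sum_{x,x'\in\cX_N}\ \sum_{x\to\tilde x}\psi(x')^2\,\psi(x)\psi(\tilde x)\,|w(\tilde x,x')-w(x,x')|^2 .
\end{equation}
The same identity holds for $A_2$ with the roles of the clocks exchanged.
\end{lemma}

\begin{proof}
Apply \eqref{eq:weighted} with $x'$ fixed. A term in which one of the two values of $w$ vanishes already has the stated form. For the other terms, both pairs are admissible, and it suffices to show that
\[
 G_1(x)^{-1}v(x,x')=G_1(\tilde x)^{-1}v(\tilde x,x').
\]
If $x'$ is idle, both sides equal $\Phi$. Otherwise $x$ and $\tilde x$ are both idle, and both values of $v$ equal $G_2(x')\Phi$. The readings of $x$ and $\tilde x$ differ by $1/K$, so they lie between the same multiples of $P$. Lemma~\ref{lem:idle} then gives $G_1(x)=G_1(\tilde x)$.
\end{proof}

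We now choose $w$ to be a logarithmic cutoff on the torus of readings.

\begin{lemma}\label{lem:upper}
There is an absolute constant $C_0$ such that $\lambda_1(H)\le C_0\kappa/\ln c$.
\end{lemma}

\begin{proof}
Define
\[
 \rho(x,x')=\max\{\dist(X(x),P\Z),\dist(X(x'),P\Z)\},\qquad
 \chi(\rho)=\begin{cases}0,&\rho\le3m,\\[2pt] \dfrac{2\ln(\rho/3m)}{\ln c},&3m<\rho<3m\sqrt c,\\[6pt] 1,&\rho\ge3m\sqrt c.\end{cases}
\]
Let $w=\chi(\rho)$ if $x$ and $x'$ are both regular, and $w=0$ otherwise. Then $0\le w\le1$, and $w$ vanishes on inadmissible pairs. Below, $x$ and $x'$ are independent with law $\Prob$. By \eqref{eq:unif},
\begin{equation}\label{eq:rho}
 \Prob(\rho\le R)\le\Bigl(\frac{2R+1}P\Bigr)^2\le\frac{9R^2}{P^2}\qquad(R\ge1).
\end{equation}
The first inequality gives $\Prob(\rho\le3m\sqrt c)\le25/c$. Together with Lemma~\ref{lem:idle} and \eqref{eq:large}, this yields $\|\Psi_w\|^2\ge1-27/c\ge1/2$.

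We split the sum in \eqref{eq:gal}. Terms with $x'$ irregular vanish. Since $\sum_{\tilde x\sim x}\psi(\tilde x)=E\psi(x)$, the terms in which $x$ or $\tilde x$ is irregular contribute at most
\[
 E\,\Prob(x\text{ is not regular})\le2K^{-2}\le\kappa/\ln c .
\]
In every remaining term the hop changes $\rho$ by at most $1/K$. Hence, with $\rho=\rho(x,x')$,
\[
 |w(\tilde x,x')-w(x,x')|\le\frac4{K\rho\ln c}\,\mathbf 1\{2m\le\rho\le4m\sqrt c\}.
\]
By \eqref{eq:sea}, $\sum_{x\to\tilde x}\psi(\tilde x)=\frac12E\psi(x)\le\frac12K\psi(x)$. These terms therefore contribute at most
\[
 \frac8{K\ln^2c}\ \mathbb E\Bigl[\rho^{-2}\,\mathbf 1\{2m\le\rho\le4m\sqrt c\}\Bigr].
\]
The range of $\rho$ is covered by at most $2\ln c$ intervals of the form $[R,2R]$. By \eqref{eq:rho}, each adds at most $36/P^2$ to the expectation. Consequently $\langle\Psi_w,A_1\Psi_w\rangle\le C\kappa/\ln c$, and the same bound holds for $A_2$.

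Finally, $\Lambda_\sigma\Psi_w=0$, and $Qv=Q\Phi=0$ whenever both clocks are idle. Thus $\langle\Psi_w,\kappa Q\Psi_w\rangle\le10\kappa/c$. The Rayleigh quotient of $\Psi_w$ gives the result.
\end{proof}

\subsection{Optimality of the area law}\label{sec:main}

We now fix $c$, once and for all, so that
\begin{equation}\label{eq:c}
 \frac{C_0}{\ln c}+\frac{18}{\sqrt c}\le\frac\gamma{32}.
\end{equation}
The local dimension $d$ in \eqref{eq:d} is then an absolute constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $a_0>0$ with the following property. Let $K$ be a sufficiently large power of two and $n=3K/8$. The stoquastic chain of Section~\ref{sec:chain}, which has $n/2$ sites of dimension $d$, has a unique ground state $\Omega$, and:
\begin{enumerate}
\item[(i)] its gap is at least $a_0/(n\ln^2n)$;
\item[(ii)] every unit vector $\Xi$ of Schmidt rank at most $4^{n-2}$ across the middle cut satisfies $|\langle\Xi,\Omega\rangle|\le1/2$;
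\item[(iii)] the entropy of $\Omega$ across the middle cut is at least $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:lower} and the min--max principle, $\lambda_2(H)\ge\kappa(\gamma-18/\sqrt c)$. With Lemma~\ref{lem:upper} and \eqref{eq:c}, this gives
\[
 \lambda_2(H)-\lambda_1(H)\ge\gamma\kappa/2 .
\]
Since $P\le18c\ln K$, and since the chain is a constant multiple of $H$, statement (i) follows.

Take the expectation of \eqref{eq:lower} in $\Omega$ and use Lemma~\ref{lem:upper} and \eqref{eq:c} again. We find $1-|\langle\Theta,\Omega\rangle|^2\le1/32$. For a suitable phase of $\Omega$, it follows that
\[
 \|\Omega-\Theta\|^2=2-2|\langle\Theta,\Omega\rangle|\le1/16 .
\]
The vector $\Theta$ is the tensor product of a clock state with $\Phi$, so its Schmidt weights are at most $4^{-n}$. Hence $|\langle\Xi,\Theta\rangle|\le(4^{n-2}4^{-n})^{1/2}=1/4$, which proves (ii).

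By (ii), the $4^{n-2}$ largest Schmidt weights of $\Omega$ sum to at most $1/4$. Each of the others is at most $4^{-(n-2)}$, and they sum to at least $3/4$. Therefore $S\ge\frac34\cdot2(n-2)\ge n$.
\end{proof}

\begin{corollary}\label{cor:main}
For all sufficiently small $\Delta$,
\[
 \frac{a_0}{2\Delta\ln^2(1/\Delta)}\ \le\ S_d(\Delta)\ \le\ \frac{(\ln(1/\Delta))^{O(1)}}\Delta .
\]
In particular, $\ln S_d(\Delta)/\ln(1/\Delta)\to1$ as $\Delta\to0$. The lower bound is attained by a stoquastic chain with gap at least $\Delta$. Every normalized matrix product state whose overlap with its ground state exceeds $1/2$ has bond dimension at least $2^{a_0/(\Delta\ln^2(1/\Delta))-4}$.
\end{corollary}

\begin{proof}
Choose the largest power of two $K$ for which $n=3K/8$ is at most $a_0/(\Delta\ln^2(1/\Delta))$. Then $n$ is at least half of this number. For small $\Delta$ we have $n\le1/\Delta$, so the gap in Theorem~\ref{thm:main}(i) is at least $\Delta$. Parts (ii) and (iii) give the lower bounds, and Theorem~\ref{thm:AKLV} gives the upper bound.
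\end{proof}

\begin{remark}
The same conclusions hold, with other constants, for every larger local dimension. Add unused levels to each site, extend each $h_i$ by zero, and penalize an unused level by $3$. A site in such a level removes at most two terms of norm at most one, so it raises the energy by at least one. Then rescale. Padding $d$ to a power of two also gives the result for chains of qubits with interactions of a fixed finite range.
\end{remark}

\section{Conclusions}

We have constructed spin chains of fixed local dimension whose ground state entropy matches the area law of \cite{AKLV} up to logarithmic factors. The optimal exponent of the inverse gap is therefore $1$, even for stoquastic chains. It also follows that no algorithm that outputs a matrix product state can avoid a worst-case cost of $\exp(\Delta^{-1+o(1)})$.

The factor $\log^2(1/\Delta)$ comes from the period of the clocks, which has to exceed the fluctuations of the Fermi sea. We do not know whether it is necessary. Our local dimension is a very large constant, and our chains are neither frustration-free nor translation invariant. The argument does not determine the exponent under either of these restrictions, or for nearest-neighbor chains of qubits.

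\appendix

\section{Technical proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:xx}}\label{app:xx}

(i) The eigenvalues are $E-2\sum_{k\in J}\cos(k+\varphi/K)$. For $J=J_0$ this equals $E(1-\cos(\varphi/K))$. The stated bound follows from $E\ge2K/\pi$ and from $1-\cos z\ge2z^2/\pi^2$ for $|z|\le\pi$.

Put $\delta=(\pi-|\varphi|)/K\ge0$. For $k\in J_0$, the point $k+\varphi/K$ is within $\pi/2-\delta$ of zero. For every other allowed $k$, its distance from zero on the circle is at least $\pi/2+\delta$. Thus the eigenvalue for any $J\ne J_0$ exceeds that for $J_0$ by at least $4\sin\delta$. If $|\varphi|\le\pi/2$, this excess is at least $4/K$. If $|\varphi|\ge\pi/2$, the eigenvalue for $J_0$ is already at least $1/(\pi K)$.

(ii) Under $\psi^2$, the positions of the ones form a determinantal process with the projection kernel $\mathsf K(t,t')=K^{-1}\sum_{k\in J_0}e^{ik(t-t')}$. Its diagonal entries are $1/2$. At cyclic distance $r\ge1$,
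\[
 |\mathsf K(t,t')|\le\frac1{K\sin(\pi r/K)}\le\frac1{2r}.
\]
By \cite[Theorem~7]{HKPV}, the number $Y$ of points in $T$ is distributed as a sum of independent Bernoulli variables, whose parameters are the eigenvalues of $\mathsf K$ restricted to $T$. There are at most $2r$ pairs $t\in T$, $t'\notin T$ at distance $r$. Hence $\mathbb EY=|T|/2$ and
\[
 \operatorname{Var}Y=\sum_{t\in T,\ t'\notin T}|\mathsf K(t,t')|^2\le\sum_{r=1}^{K/2}\frac1{2r}\le\ln K .
\]
Apply $e^z\le1+z+z^2$, valid for $|z|\le1$, to each centered Bernoulli variable. This gives $\mathbb Ee^{\pm(Y-\mathbb EY)}\le e^{\operatorname{Var}Y}\le K$, so $|Y-\mathbb EY|>m$ has probability at most $2Ke^{-m}$. There are at most $K^2$ cyclic intervals. \qed

\subsection{Proof of Lemma~\ref{lem:exp}}\label{app:exp}

Write the basis of $\cD$ as $|u,u'\rangle$, where $u,u'\in(\F_2^2)^n$ are the two halves, indexed by pair number. Then $U_\sigma|u,u'\rangle=|L_\sigma u,L_\sigma u'\rangle$, where
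\[
 (L_1u)_i=(\zeta_i,\xi_i+\zeta_i),\qquad(L_2u)_i=(\xi_i,\zeta_i+\xi_{i-1}+\xi_{i+1}),\qquad\xi_0=\xi_{n+1}=0 .
\]
Both maps preserve the form $[u,u']=\sum_i(\xi_i\zeta_i'+\zeta_i\xi_i')$. Hence the orthonormal basis
\[
 \Phi_{a,b}=2^{-n}\sum_u(-1)^{[b,u]}\,|u+a,u\rangle,\qquad a,b\in(\F_2^2)^n,
\]
satisfies $U_\sigma\Phi_{a,b}=\Phi_{L_\sigma a,L_\sigma b}$. Also $\Phi_{0,0}=\Phi$, and $Q$ projects onto the labels with $(a_1,b_1)\ne0$.

For a label $(a,b)\ne0$, consider the string $a$ if $a\ne0$, and the string $b$ otherwise. Its first nonzero letter assigns the label to one of three classes $T_{10}$, $T_{01}$, $T_{11}$. Let $T_*$ be the set of labels for which this letter occurs at index $1$. Then $Q$ acts as the identity on $T_*$. The map $L_1$ permutes the classes as
\[
 T_{10}\to T_{01}\to T_{11}\to T_{10}.
\]
The map $L_2$ sends $(T_{10}\cup T_{11})\setminus T_*$ into $T_{01}$. Indeed, a leading letter with $\xi_i=1$ at an index $i\ge2$ produces the leading letter $(0,1)$ at index $i-1$.

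The operator in the lemma annihilates $\Phi$. Let $f\perp\Phi$ be a unit vector, and let $\eta^2$ be the expectation of that operator in $f$. Write $p(T)$ for the squared norm of the part of $f$ with labels in $T$. We have $p(T_*)\le\eta^2$ and $\|U_\sigma f-f\|\le2\eta$. If $L_\sigma$ maps $T$ into $T'$, then
\[
 p(T)\le p(T')+2\|U_\sigma f-f\|\le p(T')+4\eta .
\]
For $L_1$ this gives $p(T_{01})\le p(T_{11})+4\eta\le p(T_{10})+8\eta$, so $3p(T_{01})\le1+12\eta$. For $L_2$ it gives $1-p(T_{01})-\eta^2\le p(T_{01})+4\eta$. Together these imply $1/3\le12\eta+\eta^2$, and hence $\eta\ge1/40$. \qed

\subsection{Proof of Lemma~\ref{lem:valid}}\label{app:valid}

A hop conserves the number of beads. It involves only an empty site with a bead on each side, so it also conserves every run of two or more empty sites. It preserves the cyclic order, the labels and the links of the beads, and it does not read the signs. The operator $\Lambda$ changes only signs, and it depends on the positions only through the links. Therefore $\Lambda$ commutes with $b_y$ and $b_y^*$.

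\smallskip
\noindent\textbf{Step 1: the operator $A$.}
For a state $\Psi$ of one clock and the data, let $|\Psi|(z)$ be the norm of its component with occupation pattern $z\in\{0,1\}^{\Z_N}$. An allowed hop acts unitarily between the components of two patterns. Thus
\[
 \langle\Psi,A\Psi\rangle\ge\langle|\Psi|,A^0|\Psi|\rangle,
\]
where $A^0$ is the operator \eqref{eq:A} without labels and gates. We bound $A^0$ in each conserved sector.

Suppose first that there are two adjacent empty sites. The frozen runs of empty sites cut the ring into arcs, whose end beads do not move. In an arc with $\ell$ beads, the $\ell-1$ spacings form an open XX chain, with one-particle energies $-2\cos(\pi k/\ell)$ for $1\le k<\ell$. Its lowest energy is at least
\[
 -2\sum_{1\le k\le\ell/2}\cos(\pi k/\ell)\ge-\frac{2\ell}\pi .
\]
Since $E/K\ge2/\pi$, the bead term in \eqref{eq:A} compensates for this. The last term in \eqref{eq:A} then gives $A^0\ge1$.

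Suppose next that there are $K'$ beads and no two adjacent empty sites. Then $N/2\le K'\le N$, and the spacings form an XX ring of length $K'$ with $q=N-K'$ ones. Its Fermi sea is rotation invariant, so it defines a strictly positive eigenfunction of $A^0$ on this sector. By the Perron--Frobenius theorem, the lowest eigenvalue is $EK'/K-E_{K',q}$. For $K'=K$ this is zero.

For $K'\ne K$ we have $3/(2K')\le|q/K'-1/2|\le1/2$. Since $\cos z\le1-4z^2/\pi^2$ for $|z|\le\pi/2$, it follows that $\sin(\pi q/K')\le1-9/K'^2$. Also $\sin(\pi/K')\ge(\pi/K')(1-2/K'^2)$. Hence
\[
 \frac{EK'}K-E_{K',q}\ge\frac{2K'}\pi\Bigl(1-\frac{1-9/K'^2}{1-2/K'^2}\Bigr)\ge\frac{14}{\pi K'}\ge\frac4N\ge\kappa .
\]
Thus $A\ge0$, and $A\ge\kappa$ outside the sector with $K$ beads and no two adjacent empty sites.

\smallskip
\noindent\textbf{Step 2: the operator $\Lambda$.}
Extend each linked pair $(j,-)(j,+)$ to a maximal linked string $(j,-)\cdots(j,-)(j,+)\cdots(j,+)$, and call this string a \emph{cell}. Distinct cells are disjoint. The off-diagonal terms of $\Lambda$ move the sign change inside a cell, and never alter its first or last bead. They therefore conserve the cells, the labels outside the cells, and the forbidden pairs. With these data fixed, $\Lambda$ is a sum of three kinds of terms: $1$ for each forbidden pair, $\alpha$ for each bead outside the cells, and one independent operator for each cell.

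For a cell of length $\ell\ge2$, this operator is $2-\beta+\alpha\ell$ minus the adjacency matrix of a path with $\ell-1$ vertices. Its eigenvalues are
\[
 2-2\cos(\pi k/\ell)+\alpha\ell-\beta,\qquad1\le k<\ell .
\]
The lowest is $e(\ell)-e(m)-e'(m)(\ell-m)$. For real $\ell\ge2$,
\[
 e''(\ell)=\frac{4\pi}{\ell^3}\sin\frac\pi\ell+\frac{2\pi^2}{\ell^4}\cos\frac\pi\ell\ge\frac{8\pi}{\ell^4}.
\]
So the lowest eigenvalue vanishes for $\ell=m$, and it is at least $4\pi(m+1)^{-4}\ge m^{-4}$ for every other integer $\ell\ge2$. For $\ell=m$, the second eigenvalue is $4\sin\frac{3\pi}{2m}\sin\frac\pi{2m}\ge m^{-4}$. Finally, $\alpha=2\pi m^{-2}\sin(\pi/m)\ge m^{-4}$.

Thus $\Lambda\ge0$, and its nonzero eigenvalues are at least $m^{-4}\ge\kappa$. Its kernel is spanned by the states with no forbidden pair in which every bead lies in a cell of length $m$ and every cell is in its positive ground state.

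\smallskip
\noindent\textbf{Step 3: the subspace $\cV$.}
Let $\cV$ be the kernel of $\Lambda$ in the sector with $K$ beads and no two adjacent empty sites. In this sector all consecutive beads are linked. The absence of forbidden pairs then forces the color to increase by one from each cell to the next. So $\cV$ has exactly one basis vector for each valid configuration. Hops carry the signs along with the beads, which gives (i). Steps 1 and 2 give (ii). \qed

\end{document}
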